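\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sect}[2]{\par\bigskip\noindent{\bf \S #1. #2.}}
\newcommand{\stmt}[1]{\par\medskip\noindent{\bf #1.}}

\begin{document}
\title{On the Topological Types of Cremer Quadratic Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topology of the Julia set of a Cremer quadratic polynomial
bounds the growth of the partial quotients of its rotation number. It follows
that every homeomorphism class of these Julia sets is meager, and that
continuum many of them are pairwise non-homeomorphic, even locally. J.~Milnor
asked for a topological model of such a Julia set. Our result shows that no
single model, and no countable list of models, can cover all cases.
\end{abstract}
\maketitle

\sect{1}{Introduction} Consider the quadratic polynomials
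\begin{equation}
f=f_\theta: z\mapsto e^{2\pi i\theta}z+z^2,
\end{equation}
where $\theta\in(0,1)$ is irrational. We write $\theta=[a_1,a_2,\ldots]$ for
the continued fraction and $p_n/q_n$ for the convergents, so that
$q_{n+1}=a_{n+1}q_n+q_{n-1}$. Brjuno and Yoccoz \cite{Yoc} showed that $f$
fails to be linearizable at $0$ exactly when
$$\sum_{n\geq 1}\frac{\log q_{n+1}}{q_n}=\infty.$$
In this case we call $\theta$ a {\it Cremer number}. These numbers form a dense
$G_\delta$ set. For each of them the Julia set $J=J_\theta$ consists of all
points with bounded orbit. It is a continuum with connected complement and
empty interior.

Milnor \cite[Problem 2]{Mil1} asked for a topological model of $J_\theta$. One
might expect a single model to fit every $\theta$. The preimages of an
invariant continuum, the mother hedgehog, are dense in $J_\theta$. They are
attached to one another along a tree which does not depend on $\theta$, and the
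mother hedgehog has turned out to be the same space whenever its topological
type has been determined. We show that this expectation is wrong. Given a
Cremer number $\theta'$, there is a function $\psi$ such that
$a_{n+1}\leq\psi(q_n)$ holds eventually for every Cremer number $\theta$ whose
Julia set is homeomorphic to $J_{\theta'}$, even locally (Theorem 8). Thus each
topological type is meager, and there are continuum many types (Corollary 9).

The reason is the following. The tree can be recovered from the topology of
$J$, so counting steps in it has a topological meaning. When $a_{n+1}$ is very
large, $f$ is close to a parabolic map. One branch of the tree then creeps
through the parabolic bottleneck for about $a_{n+1}$ steps, and afterwards
covers a definite distance in a number of steps bounded in terms of $q_n$
alone. In a fixed Julia set, stretches of a given speed occur only boundedly
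far out in the tree.

\sect{2}{Definitions} The critical point of $f$ is $c=-e^{2\pi i\theta}/2$, and
$f\circ\iota=f$ for the involution $\iota(z)=2c-z$. If $|z|>2$, the orbit of
$z$ increases in modulus and escapes. We denote the second fixed point of $f$
by $\beta$.

Let $\theta$ be a Cremer number. We use the standard facts about {\it external
rays} in \cite[\S 18]{Mil2}. The ray of angle $0$ lands at $\beta$. Hence the
rays with dyadic angles land at iterated preimages of $\beta$, and each of
these points receives a ray. The dyadic rays in any interval of angles land at
infinitely many different points.

We will often use the following property of $J$:
\begin{enumerate}
\item[(U)] The intersection of any two subcontinua of $J$ is connected.
\end{enumerate}
Indeed, otherwise their union would separate the plane by Janiszewski's
theorem, and $J$ would have interior. It follows that $J$ contains no simple
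closed curve, and that two points $x,y$ are joined by at most one arc in $J$.
When this arc exists we call it $[x,y]$. By (U), it lies in every subcontinuum
of $J$ which contains $x$ and $y$.

We say that $\theta$ has {\it bounded type} if $\sup a_n<\infty$. Then $f$ has a
Siegel disk about $0$ whose closure is a Jordan disk with $c$ on its boundary,
and $f$ is conjugate on this closed disk to the rotation by $\theta$
\cite{Dou}.

\sect{3}{Some Known Results} The next theorem collects what we need, and what
is most relevant, from earlier work on Cremer Julia sets.

\stmt{Theorem 1} {\it Let $\theta$ be a Cremer number.}
\begin{enumerate}
\item[(a)] {\it $J$ is not locally connected} \cite{Sul}. {\it A point at which
two external rays land must be an iterated preimage of $0$} \cite{SZ}.
\item[(b)] {\it There is a continuum $H\subset J$, the mother hedgehog, which
contains $0$ and $c$ and which $f$ maps homeomorphically onto itself. It is a
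union of arcs $I_\phi$, called hairs, indexed by a subset of
$\mathbb R/\mathbb Z$. The hairs start at $0$ and are otherwise disjoint, and
$f(I_\phi)=I_{\phi+\theta}$} \cite{DL1,DL2}.
\item[(c)] {\it As $\theta'\to\theta$ through numbers of bounded type, the
closed Siegel disk of $f_{\theta'}$ converges to $H$ in the Hausdorff metric}
\cite{DL1,DL2}.
\item[(d)] {\it There is a universal $N$ such that $H$ is a Cantor bouquet
whenever all $a_n\geq N$} \cite{Che}. {\it Any two Cantor bouquets are
homeomorphic} \cite{BuO}.
\end{enumerate}
Parts (b) and (c) are due to Dudko and Lyubich; see the Mother Hedgehog Theorem
and properties (III) and (VI) in \cite[\S 1]{DL1}. Hedgehogs were introduced by
P\'erez-Marco \cite{Per}, and an extension of (d) to all Cremer numbers is
announced in \cite{Lim}. Our main theorem uses only (b), (c) and a theorem of
Dudko and Lim stated in \S 4.

Blokh and Oversteegen \cite{BO} divided Cremer Julia sets into two possible
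classes, ``solar'' and ``red dwarf'', and solar examples were found in
\cite{BBCO}. As far as we know, no two Cremer quadratic Julia sets have
previously been shown to be non-homeomorphic. Three ideas used below come from
elsewhere. Trees of preimages with addresses were used for Siegel polynomials
in \cite{Pet} and \cite{YZ}. The long excursions created by perturbing a
parabolic map go back to Douady and S{\o}rensen \cite{Sor}. Telling continua
apart by an asymptotic count is as old as \cite{War}.

\sect{4}{Bubbles} In this section $\theta$ is either a Cremer number or a
number of bounded type. In the second case $H$ denotes the closed Siegel disk.
Put $c_j=(f|_H)^{j}(c)$ for $j\in\mathbb Z$. These points are distinct. Let
$H'=\iota(H)$. Then $f^{-1}(H)=H\cup H'$, and $H\cap H'=\{c\}$ because $f$ is
injective on $H$.

The critical values $c_1,c_2,\ldots$ of the iterates of $f$ lie outside $H'$,
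which does not separate the plane. So for $g\geq0$ the set $f^{-g}(H')$ has
$2^g$ components, each mapped homeomorphically onto $H'$ by $f^g$. We call them
the {\it bubbles of generation $g$}, and we count $H$ as the bubble of
generation $-1$. A bubble $B$ of generation $g$ is mapped homeomorphically onto
$H$ by $f^{g+1}$. The point of $B$ which goes to $0$ is its {\it center}. If
$g\geq0$, the point which goes to $c_1$ is its {\it root}. The centers are
exactly the iterated preimages of $0$, and each bubble contains just one of
them.

If $z\in B$ also lies in a bubble of lower generation, then
$f^g(z)\in H\cap H'$, so $z$ is the root of $B$. Conversely, the root lies in
$f^{-g}(H)$, which is the union of the bubbles of lower generation. No point is
the root of two bubbles, since $c$ is not periodic. Thus the root of $B$ lies
in exactly one bubble of lower generation, the {\it parent} of $B$. This makes
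the set of bubbles into a tree, and two bubbles meet only if they are adjacent
in it. The children of $B$ are attached at the points which $f^{g+1}$ sends to
$c_0,c_{-1},c_{-2},\ldots$, one at each point.

We give $H$ the empty {\it address}. If $B$ has address $w$, its child attached
at the point corresponding to $c_{-k}$ gets the address $wk$, that is, $w$
followed by the entry $k\geq 0$. The center of the bubble with address $w$ is
written $x_w$. The action of $f$ on addresses is
$$(k_1,k_2,\ldots)\mapsto(k_1-1,k_2,\ldots)\quad\text{if }k_1>0,\qquad
(0,k_2,\ldots)\mapsto(k_2,\ldots).$$
We write $P_k$ for the bubble with address $(k)$. It has generation $k$ and root
$c_{-k}$, and $P_0=H'$. Finally, $d(x,y)$ denotes the distance in the tree
between the bubbles with centers $x$ and $y$.

Let $\theta'\to\theta$, with $\theta'$ of bounded type and $\theta$ a Cremer
number. The branches of $f^{-g}$ on a small Jordan neighborhood of $H'$ move
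continuously with the parameter. So by Theorem 1(c) the bubbles of each
generation converge, together with their centers and roots. A parent contains
the root of its child, and hence addresses are preserved in the limit.

We need the following parts of \cite[Theorem A]{DLim}, which builds on
\cite{DL1}.

\stmt{Theorem 2 (Dudko--Lim)} {\it There is a constant $K>1$ with the following
property. For every $\theta$ of bounded type, each bubble $B$ is contained in a
closed $K$-quasidisk $\hat B$, its pseudo-bubble, in such a way that
$f(\hat B)$ is the pseudo-bubble of $f(B)$ whenever $B\neq H$. Moreover, if
$q_n\leq k<q_{n+1}$, then}
\begin{equation}
K^{-1}|c_{-k}-c_{q_n-k}|\leq\diam P_k\leq\diam\hat P_k\leq
K|c_{-k}-c_{q_n-k}|.
\end{equation}

Taking $k=1$, we see that $\hat H=f^2(\hat P_1)$ lies in a disk $|z|\leq R$,
with $R\geq2$ independent of $\theta$. Hence $f^l$ is bounded by $R$ on a
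pseudo-bubble of generation $g$ for all $0\leq l\leq g+1$. Also, a
$K$-quasidisk contains a round disk whose radius is a definite fraction of its
diameter. Together these facts give:
\begin{enumerate}
\item[($*$)] Let $\theta_i$ be numbers of bounded type converging to a real
number $\theta_\infty$. For each $i$ let $\hat B_i$ be a pseudo-bubble of
$f_{\theta_i}$, with generation tending to infinity and diameter bounded away
from zero. Then infinitely many $\hat B_i$ contain a common round disk, and
every point of this disk has a bounded orbit under $f_{\theta_\infty}$.
\end{enumerate}

\stmt{Proposition 3} {\it Let $\theta$ be a Cremer number.}
\begin{enumerate}
\item[(a)] {\it For every $\varepsilon>0$ there is $g_0$ such that, for all
$\theta'$ of bounded type close enough to $\theta$, the pseudo-bubbles of
generation at least $g_0$ have diameter less than $\varepsilon$. In particular,
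the diameters of the bubbles of $f_\theta$ tend to zero with the generation.}
\item[(b)] {\it $c_{-q_n}\to c$ as $n\to\infty$.}
\item[(c)] {\it The lifts under $f^g$ of a fixed path or continuum in
$\C\setminus H$ have diameters tending uniformly to zero as $g\to\infty$.}
\end{enumerate}

If (a) failed, ($*$) would produce a disk inside $J_\theta$. For (b), take
$k=q_n$ in (2) to get $|c_{-q_n}-c|\leq K\diam P_{q_n}$, let $\theta'\to\theta$,
and use (a). For (c), note that all branches of $f^{-g}$ are defined on a
bounded disk disjoint from $H$, and they form a normal family there. Every limit
function as $g\to\infty$ is constant, since otherwise its image would be an
open subset of $J$. It remains to cover the given set by finitely many such
disks. \qed

\sect{5}{Recognizing the Tree} Let $\theta$ be a Cremer number. By Theorem
1(b), each bubble is a union of hairs issuing from its center. The points $c_j$
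lie on different hairs of $H$. Hence the points at which the parent and the
children of a bubble are attached lie on different hairs of that bubble.
Consequently any two centers $x,y$ are joined by an arc in $J$, which follows
the path between them in the tree and passes through the center of each bubble
on that path. Thus
\begin{equation}
d(x,y)+1=\text{the number of centers on }[x,y].
\end{equation}
We also see:
\begin{enumerate}
\item[(T)] The three arcs joining any three centers have exactly one common
point, and this point is a center.
\end{enumerate}
The aim of this section is to show that $d$ is a topological invariant.

\stmt{Proposition 4} {\it Let $\theta,\theta'$ be Cremer numbers, and let $h$
be a homeomorphism from a nonempty open set $U\subset J_\theta$ onto an open
subset of $J_{\theta'}$. Then there are an address $u$ and a compact set
$Y\subset U$ containing the centers $x_{uw}$ for all addresses $w$, such that
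$h$ sends these centers to centers and preserves the distances $d$ between
them.}
\medskip

We first construct some subcontinua of $J$ with nonempty interior. Since $f$
fixes no hair, $\beta\notin H$. So no iterated preimage of $\beta$ lies in a
bubble.

Join the centers with addresses $(0),(0,0),(0,0,0),\ldots$ in succession. This
gives a path $\tau:[0,\infty)\to J$, which we can parametrize so that
$f(\tau(t+1))=\tau(t)$. By Proposition 3(a), $|\tau(t+1)-\tau(t)|\to0$. The
accumulation set of $\tau$ is therefore a connected set of fixed points, so
$\tau$ converges to $0$ or to $\beta$. The Snail Lemma \cite[\S 16]{Mil2},
applied to the local inverse of $f$ at $0$, excludes $0$. Hence $\tau$ converges
to $\beta$. Pulling back, we see that the path through the centers
$x_w,x_{w0},x_{w00},\ldots$ converges to an iterated preimage of $\beta$ for
every nonempty address $w$.

For such an address, let $\Lambda_w$ be the union of the two paths through
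$$x_w,\ x_{w0},\ x_{w00},\ldots\qquad\text{and}\qquad
x_w,\ x_{w1},\ x_{w10},\ x_{w100},\ldots$$
together with their limits. As $J$ contains no simple closed curve, $\Lambda_w$
is an arc. It meets $[0,x_w]$ only at $x_w$, and it misses $H$. Add an external
ray at each end of $\Lambda_{(0)}$, and the point $\infty$, to obtain a Jordan
curve $\Gamma_{(0)}$. Let $\Omega_{(0)}$ be the side of this curve which does
not contain $H$. Its closure in $\C$ is simply connected and contains no
critical value of an iterate. If $w$ has generation $g$, the branch of $f^{-g}$
sending $x_{(0)}$ to $x_w$ therefore carries $\Omega_{(0)}$ to a region
$\Omega_w$ which does not contain $0$. This region is bounded by a Jordan curve
$\Gamma_w$ made of $\Lambda_w$, two rays and $\infty$. Put
$$V_w=J\cap\Omega_w,\qquad Y_w=V_w\cup\Lambda_w.$$
The set $V_w$ is open in $J$. It is nonempty, because $\Omega_w$ contains the
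rays in an interval of angles, and only two preimages of $\beta$ lie on
$\Gamma_w$. The set $Y_w$ is a continuum, since $J$ and $\Lambda_w$ are
connected and $V_w$ is open and closed in $J\setminus\Lambda_w$. By Proposition
3(c), $\diam Y_w\to0$ as the generation of $w$ tends to infinity.

Now fix any center $x=x_u$, and consider the continua
$$E_k=[x,x_{uk}]\cup Y_{uk},\qquad k=0,1,2,\ldots$$
For $l\neq k$, the connected set $[0,x_{ul}]\cup(\Gamma_{ul}\cap\C)$ contains
$0$ and misses $\Gamma_{uk}$, so it lies outside the closure of $\Omega_{uk}$.
The same holds with $k$ and $l$ exchanged. It follows that $\Omega_{uk}$ and
$\Omega_{ul}$ have disjoint closures in $\C$, and that $E_k\cap E_l=\{x\}$.
Applying (U) to $E_k\cup E_l$, we conclude:
\begin{enumerate}
\item[(E)] Every subcontinuum of $J$ which meets two of the sets $E_k$ contains
$x$.
\end{enumerate}

We can now prove the proposition. Centers are dense in $J_\theta$, so there is
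an address $w_0$ with $Y_{w_0}\subset U$. Write $Y,V,\Lambda$ for
$Y_{w_0},V_{w_0},\Lambda_{w_0}$. We claim that a point $x\in V$ is a center if
and only if $h(x)$ is a center.

Suppose that $x$ is a center. By (E), at most one of its continua $E_k$ meets
$\Lambda$. The others lie in $V$, since they are connected and $V$ is open and
closed in $J_\theta\setminus\Lambda$. Take three of them. Each has nonempty
interior in $J_\theta$, so its image under $h$ contains a center of
$J_{\theta'}$. By (U), the arcs joining these three centers lie in $h(Y)$. The
preimage of each arc is a continuum which meets two of the $E_k$, and so
contains $x$. Hence $h(x)$ lies on all three arcs, and it is a center by (T).
This argument used only that $Y$ is a continuum, that $V\subset Y$ is open in
the Julia set, and that $Y\setminus V$ is a continuum. The sets $h(Y)$ and
$h(V)$ have the same properties, so the converse follows by applying it to
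$h^{-1}$.

Choose a center $x_u\in V$. The arc $[0,x_u]$ must meet $\Lambda$. For any $w$,
the set $[0,x_{uw}]\cap\Lambda$ is connected by (U) and does not contain $x_u$.
So $[x_u,x_{uw}]$ misses $\Lambda$ and lies in $V$. Thus all the centers
$x_{uw}$, and all the arcs between them, lie in $V$. The proposition now follows
from the claim and (3). \qed

\medskip
If $h$ is a homeomorphism of the whole Julia sets, the same argument with
$Y=V=J_\theta$ shows that $h$ induces an isomorphism of the trees. So the
countable set singled out in Theorem 1(a) is determined by the topology of $J$.

\sect{6}{Fast Stretches} We next find branches of the tree which follow the
backward orbit $c_{-k}$. Let $\theta$ be a Cremer number. Fix a sign
$\sigma=\pm1$ and a loop $\gamma$ in $\C\setminus H$, based at the center of
$P_0$, with winding number $\sigma$ about $H$. Let $\gamma_k$ be the lift of
$\gamma$ under $f^k$ which starts at the center of $P_k$. It ends at the center
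$z_k$ of some bubble of generation $k$. By Proposition 3(a) and (c),
\begin{equation}
|z_k-c_{-k}|\to0\qquad\text{as }k\to\infty.
\end{equation}
Call an integer $k\geq1$ a {\it record} if the fractional part of
$\sigma k\theta$ is smaller than that of $\sigma i\theta$ for all $0<i<k$.

\stmt{Proposition 5} {\it The address of $z_0$ is $(0)$. For $k\geq1$, the
address of $z_k$ is obtained from that of $z_{k-1}$ by putting a new entry $0$
in front if $k$ is a record, and by adding $1$ to the first entry if it is
not.}
\medskip

The addresses and records up to a given $k$ do not change if we replace
$\theta$ by a nearby number of bounded type, moving $\gamma$ slightly with its
base point. So we may assume that $H$ is a closed Jordan disk. Orient
$\partial H$ according to $\sigma$. Let $A_k$ be the arc of $\partial H$ which
starts at $c_{-k}$ and ends at the next of the points
$c_0,c_{-1},\ldots,c_{-k}$. Thus $A_0$ is the whole circle. An integer $k\geq1$
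is a record exactly when $A_k$ ends at $c_0$, and this happens exactly when
$c_1\in A_{k-1}$.

Let $\pi_k$ be a path which runs inside $P_k$ from the root to the center,
follows $\gamma_k$ to $z_k$, and then passes through the bubble of $z_k$ and its
successive ancestors until it reaches $H$. Apart from its ends, $\pi_k$ lies in
$\C\setminus H$. We show by induction that $\pi_k$ has the same ends as $A_k$
and is homotopic to $A_k$ in the complement of the interior of $H$. The rule for
the addresses will come out along the way. The case $k=0$ is clear.

For the inductive step, push $A_{k-1}$ slightly off $H$, keeping its ends
fixed, and lift it by $f$ starting at $c_{-k}$. The map $f$ is a covering over
$\C\setminus H$ and is unbranched over the two ends. So this lift has the same
ends as the lift of $\pi_{k-1}$, and is homotopic to it.

If $c_1\notin A_{k-1}$, the lifted arc runs along $A_k$. Then the lift of
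$\pi_{k-1}$ ends on $H\setminus\{c\}$ and can be taken as $\pi_k$. The address
of $z_k$ is that of $z_{k-1}$ with its first entry increased by $1$.

If $c_1\in A_{k-1}$, the lifted arc runs along $A_k$ until it comes near $c$.
It cannot enter $H\cup H'$, so it turns there and continues along
$\partial H'$. Then the lift of $\pi_{k-1}$ ends on $H'\setminus\{c\}$. Hence
$z_k$ belongs to a descendant of $H'$, and its address is that of $z_{k-1}$
with $0$ in front. The path $\pi_k$ is this lift followed by an arc in the disk
$H'$ back to $c$, so it is homotopic to $A_k$. \qed

\medskip
By Proposition 3(b), the point $c_{-q_{n+1}}$ is near $c$. The following lemma
will show that, when $a_{n+1}$ is large, a controlled number of iterates of
$f^{q_n}$ takes it near $0$.

\stmt{Lemma 6} {\it For every $q\geq1$ there is an integer $M(q)\geq q$ with the
following property. If $\theta$ has bounded type, $q_n=q$ and
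$a_{n+1}\geq M(q)$, then for some $1\leq j\leq M(q)$ the pseudo-bubble
$\hat P_{q_{n+1}-jq}$ meets the disk $|z|<1/10$.}
\medskip

Suppose not. Then there are numbers $\theta_i$ of bounded type, each having a
convergent with denominator $q$ followed by a partial quotient at least $i$, for
which the conclusion fails for all $j\leq i$. Let $k_i\to\infty$ be the
denominator of the next convergent of $\theta_i$. Passing to a subsequence, we
may assume that $\theta_i\to p/q$. The limit map $f_{p/q}$ has a parabolic fixed
point at $0$. This point attracts the critical point, and every interior point
of the filled Julia set.

After passing to a further subsequence, we can find points
$\zeta_i\in\hat P_{k_i}$ converging to a point $\zeta$ attracted to $0$. If the
diameters of $\hat P_{k_i}$ do not tend to zero, this follows from ($*$). If
they do tend to zero, we take the roots, which converge to the critical point by
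(2). Choose $j\geq1$ with $|f_{p/q}^{jq}(\zeta)|<1/10$. For large $i$, the point
$f_{\theta_i}^{jq}(\zeta_i)$ lies both in $\hat P_{k_i-jq}$ and in the disk
$|z|<1/10$. This is a contradiction. \qed

\stmt{Proposition 7} {\it Let $\theta$ be a Cremer number. For every
sufficiently large $n$ with $a_{n+1}\geq M(q_n)$, there are centers $x,y$ such
that}
$$d(0,x)>a_{n+1},\qquad d(x,y)\leq3M(q_n),\qquad|x-y|\geq1/4.$$

Fix a loop $\gamma$ for each of the two signs once and for all. Given $n$, use
the sign $\sigma$ of $q_{n-1}\theta-p_{n-1}$, and write $q=q_n$ and
$a=a_{n+1}$. By the theory of continued fractions, the numbers
$$s_i=q_{n-1}+iq,\qquad 0\leq i\leq a,$$
are consecutive records, and $s_a=q_{n+1}$. By Proposition 5, the address of
$z_{s_0}$ has the form $(0,w)$, where $w$ has at most $q_{n-1}$ entries. The
same proposition shows that the address of $z_{s_i}$ is
\begin{equation}
(0,\underbrace{q-1,\ldots,q-1}_{i\text{ times}},w).
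\end{equation}

Apply Lemma 6 to numbers $\theta'$ of bounded type tending to $\theta$. Along a
subsequence we get the same $j\leq M(q)\leq a$. The pseudo-bubble in the lemma
has generation $s_{a-j}\geq q_{n-1}$. If $n$ is large, its diameter is less than
$1/50$ by Proposition 3(a). It contains the root $c_{-s_{a-j}}$, so in the limit
$$|c_{-s_{a-j}}|\leq1/10+1/50.$$
Set $x=z_{s_a}$ and $y=z_{s_{a-j}}$. For large $n$, (4) gives $|y|\leq1/7$,
while (4) and Proposition 3(b) give $|x-c|\leq1/10$. Since $|c|=1/2$, we get
$|x-y|\geq1/4$. Finally, (5) shows that $d(0,x)>a$ and that
$d(x,y)\leq j+2q_{n-1}\leq3M(q)$. \qed

\sect{7}{The Theorem} We are ready for the main result.

\stmt{Theorem 8} {\it For every Cremer number $\theta'$ there is a function
$\psi:\mathbb N\to\mathbb N$ with the following property. Let
$\theta=[a_1,a_2,\ldots]$ be a Cremer number such that some nonempty open subset
of $J_\theta$ is homeomorphic to an open subset of $J_{\theta'}$. Then}
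$$a_{n+1}\leq\psi(q_n)\qquad\text{\it for all but finitely many }n.$$

For $\varepsilon>0$ and $m\geq1$, consider all pairs of centers
$x',y'\in J_{\theta'}$ with $d(x',y')\leq m$ and $|x'-y'|\geq\varepsilon$. Let
$D(\varepsilon,m)$ be the supremum of $d(0,x')$ over these pairs, or $0$ if
there are none. This number is finite. In fact, the arc $[x',y']$ is covered by
at most $m+1$ bubbles, one of which must have diameter at least
$\varepsilon/(m+1)$. By Proposition 3(a) there are only finitely many such
bubbles, and $x'$ is within $m$ steps of one of them. Define
$$\psi(q)=M(q)+q+D\bigl(1/q,\,3M(q)\bigr).$$

Let $h$ be a homeomorphism between open subsets of $J_\theta$ and
$J_{\theta'}$, and take $u$ and $Y$ from Proposition 4. There is an iterate
$f^l$ such that $f^l(x_{uw})=x_w$ for every address $w$. The map
$f^l\circ h^{-1}$ is uniformly continuous on $h(Y)$. So there is
$\varepsilon>0$ such that, for all addresses $w,w'$,
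$$|x_w-x_{w'}|\geq1/4\quad\Longrightarrow\quad
|h(x_{uw})-h(x_{uw'})|\geq\varepsilon.$$

Let $n$ be large. If $a_{n+1}<M(q_n)$, there is nothing to prove. Otherwise let
$x_w$ and $x_{w'}$ be the two centers given by Proposition 7, and put
$x'=h(x_{uw})$ and $y'=h(x_{uw'})$. By Proposition 4 these are centers of
$J_{\theta'}$, with
$$d(h(x_u),x')>a_{n+1},\qquad d(x',y')\leq3M(q_n),\qquad
|x'-y'|\geq\varepsilon.$$
Therefore
$$a_{n+1}<d(0,h(x_u))+D\bigl(\varepsilon,3M(q_n)\bigr).$$
The right side is at most $\psi(q_n)$ as soon as $q_n$ exceeds both
$1/\varepsilon$ and $d(0,h(x_u))$. This proves Theorem 8. \qed

\stmt{Corollary 9}
\begin{enumerate}
\item[(a)] {\it For any countable family of topological spaces, the set of
Cremer numbers $\theta$ for which $J_\theta$ is homeomorphic to one of them is
meager.}
\item[(b)] {\it There is a Cantor set of Cremer numbers whose mother hedgehogs
are all homeomorphic, while no two of their Julia sets have homeomorphic
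nonempty open subsets.}
\end{enumerate}

For fixed $\psi$ and $n_0$, the numbers which satisfy $a_{n+1}\leq\psi(q_n)$
for all $n\geq n_0$ form a closed, nowhere dense subset of the irrationals.
With Theorem 8 this gives (a).

The same sets are closed and nowhere dense in the space of irrationals with all
$a_n\geq N$, where $N$ is the constant of Theorem 1(d). The Cremer numbers in
this space form a dense $G_\delta$ subset $X$, which is a Polish space without
isolated points. By the limit property in \S 4, each center $x_w$ depends
continuously on $\theta'\in X$. Hence $\psi$ is a Borel function of $\theta'$.
The pairs $(\theta,\theta')\in X\times X$ which satisfy the conclusion of
Theorem 8 thus form a Borel set whose section over each $\theta'$ is meager.
This set is meager by the Kuratowski--Ulam theorem \cite[8.41]{Kec}. By
Mycielski's theorem \cite[19.1]{Kec}, there is a Cantor set in $X$ no two
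distinct points of which form such a pair. Together with Theorem 1(d), this
proves (b). \qed

\medskip
Theorem 8 is not a classification, and the function $M$ comes from a
compactness argument. We do not know whether $J_\theta$ and $J_{\theta'}$ can be
homeomorphic for Cremer numbers other than $\theta'=\theta$ and
$\theta'=1-\theta$.

\end{document}
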